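\documentclass[12pt,a4paper]{amsart}
\usepackage[left=25mm,right=25mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\R}{\mathcal{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Open problem}

\title{Undecidability and robust draws in Strong Ramsey games for graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the \emph{Strong Ramsey game} $\R(B,\G)$, two players $P_1$ and $P_2$ take turns claiming edges of a graph $B$, starting with $P_1$. The first to own a copy of a member of the finite family $\G$ of finite graphs wins, and infinite play is a draw. We prove that no algorithm decides, given $\G$, whether $P_1$ wins on the infinite complete graph. For single targets, we prove that no fixed head start guarantees a win: for all $d$ and $w$, every graph is an induced subgraph of a $d$-connected graph $G$ such that $P_2$ draws $\R(K_{\aleph_0},G)$ even if $P_1$ begins with $w$ extra edges.
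\end{abstract}

\maketitle

\section{Introduction}
Beck \cite{Beck02,Beck08} asked whether $P_1$ wins $\R(K_{\aleph_0},K_k)$ for every $k$. On a large finite complete graph she wins whatever the target, by Ramsey's theorem and strategy stealing \cite[Theorem 1.3.1]{HKSS}. She wins the infinite game exactly when the number of moves she needs stays bounded as the board grows (see \cite{DHT}). For cliques this is known only up to $k=4$, by work of Bowler and Gut \cite{BG}.

Hefetz, Kusch, Narins, Pokrovskiy, Requil\'e and Sarid \cite{HKN} found a $5$-uniform hypergraph whose game is a draw, and posed the following problem.
\begin{question}\label{q}
Is $\R(K_{\aleph_0},G)$ a draw for some finite graph $G$?
\end{question}
David, Hartarsky and Tiba \cite{DHT} lowered the uniformity to $4$, and Bowler and Ortm\"uller \cite{BO} lowered it to $3$. For graphs, draws were found in \cite{DHT} and by Ai, Gao, Xu and Yan \cite{AGXY} on a board consisting of two disjoint infinite complete graphs. All these targets have a vertex of degree at most $2$, and all the proofs count the lead of $P_1$ exactly.

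Behind this work lies the wish to know which targets $P_1$ wins. In Section~\ref{sec:und} we show that, for finite families of graphs, there is no computable answer. Given a Turing machine, we construct a family $\G$ such that $\R(K_{\aleph_0},\G)$, played from the empty board, is a win for $P_1$ if the machine halts and a draw otherwise. Consequently, no computable function of $\G$ bounds the length of her wins.

In Section~\ref{sec:head} we turn to single graphs and answer Open problem~\ref{q} in a strong form. The target may have any prescribed induced subgraph and arbitrarily high connectivity, and the draw survives any prescribed head start for $P_1$. It follows that every graph, in particular every clique, becomes a draw after adding one suitable component. We do not settle Beck's question, and we do not prove undecidability for a single target graph.

Our drawing strategies follow the plan introduced in \cite{HKN} and developed in \cite{DHT,AGXY,BO}: build a core, block the opponent, then distract her with endless threats. In \cite{HKN} the core is rigid and is built without wasting a move, which was regarded in \cite{DHT} as infeasible for graphs. Both of our theorems rest on Section~\ref{sec:frame}, where we construct very large graphs with these two properties.

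\section{Notation, Definitions and Basic Results}
All graphs are simple, and all except the board are finite. As in \cite{BO}, $P_1$ is \emph{she} and her edges are \emph{violet}, while $P_2$ is \emph{he} and his edges are \emph{blue}. A vertex is \emph{fresh} if it meets no claimed edge. A strategy of $P_2$ is \emph{drawing} if $P_1$ never wins against it. By strategy stealing, the game is then a draw. We write $[k]=\{1,\dots,k\}$.

We use two standard facts. Adding a vertex with at least $\kappa$ neighbors preserves $\kappa$-connectivity. Two disjoint $\kappa$-connected graphs joined by a matching of size $\kappa$ form a $\kappa$-connected graph.

\begin{definition}
A graph $H$, possibly with isolated vertices, is \emph{fast} if a player can claim a copy of $H$ in $e(H)$ moves whenever the opponent claims at most one edge between any two of them.
\end{definition}
From any finite position, a fast graph can be built on vertices that are fresh in that position. Hence disjoint unions of fast graphs are fast.

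\begin{lemma}\label{lem:ext}
Let $H$ be fast, and add a vertex $x$ with neighbors $u_1,\dots,u_t$. Suppose that, for each $i$, the automorphisms of $H$ fixing $u_1,\dots,u_{i-1}$ send $u_i$ to at least $i$ different vertices. Then the new graph is fast.
\end{lemma}
\begin{proof}
The player builds $H$ and takes a fresh vertex $x$ outside his copy. Before his $i$th edge at $x$, the opponent has at most $i-1$ edges there. So he can relabel his copy by an automorphism fixing $u_1,\dots,u_{i-1}$ in such a way that $xu_i$ is unclaimed, and then claim it.
\end{proof}

Disjoint labeled copies of a graph $B$ in $H$ are \emph{interchangeable} if every permutation of them, extended by the identity, is an automorphism of $H$. Lemma~\ref{lem:ext} gives the following rule.
\begin{itemize}
\item[$(*)$] If a fast graph contains $n$ interchangeable copies of $B$, it stays fast when we add a vertex adjacent to at most one vertex outside them and to the same vertex of $B$ in at most $n/2$ of them.
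\end{itemize}

\begin{lemma}\label{lem:cover}
Let $B$ be fast, let $\mu\colon V(B)\to\mathbb N_0$ have sum $r\ge1$, and let $\eta>0$. There is an $h$ such that, for infinitely many $n$, one obtains a fast graph by joining $h$ new vertices, called \emph{hubs}, to $n$ disjoint copies of $B$, with the following properties.
\begin{enumerate}
\item In every copy, each vertex $x$ is adjacent to at most $\mu(x)$ hubs. All but $\eta n$ copies are \emph{complete}, meaning that equality holds for every $x$.
\item Some $2^{-r}n$ complete copies are interchangeable.
\item The degrees of the hubs tend to infinity with $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x_1,\dots,x_r$ list each vertex $x$ exactly $\mu(x)$ times. Choose $L$ with $r2^{-L}\le\eta$, and let $n$ be a multiple of $2^{rL}$. Begin with a single class containing all copies. In round $i\in[r]$, add $L$ hubs for each class. Join the first to $x_i$ in half of the copies of the class, the second to $x_i$ in half of the remaining copies, and so on. The $L$ sets of copies used become classes for the next round. The remaining fraction $2^{-L}$ is never used again.

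Each class stays interchangeable, so the graph is fast by $(*)$. There are $L+\dots+L^r$ hubs, each of degree at least $2^{-rL}n$. The copies surviving all rounds are complete, and always following the first hub gives the class in (ii).
\end{proof}

\begin{lemma}\label{lem:conn}
Let $H$ be fast, $X\subseteq V(H)$ and $\kappa\ge1$. One can add a set $N$ of vertices, with all their neighbors in $X\cup N$, so that the graph stays fast and $X\cup N$ induces a $\kappa$-connected graph.
\end{lemma}
\begin{proof}
Add a disjoint graph given by Lemma~\ref{lem:cover} for $B=K_1$ and $\mu=\kappa$. Let $Z$ be its set of $2^{-\kappa}n$ interchangeable complete vertices. Let $U$ consist of $X$, the hubs and the incomplete vertices. For small $\eta$ and large $n$ we have $\kappa^2|U|+2\kappa\le|Z|$. For each $u\in U$, add $\kappa$ vertices, each adjacent to $u$ and to $\kappa$ vertices of $Z$ not used before. This is allowed by $(*)$.

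The set $Z$ and its $\kappa$ hubs span a $K_{\kappa,|Z|}$. Add to this, in order, the vertices just created, the rest of $U$, and the other complete vertices. Each has at least $\kappa$ earlier neighbors.
\end{proof}

The next proof uses the classical method of nested neighborhoods (see \cite{Beck08}).
\begin{lemma}\label{lem:univ}
Every graph $J$ is an induced subgraph of a fast graph.
\end{lemma}
\begin{proof}
Let $V(J)=[k]$ and $n_i=(3k)^{3k+1-i}$. The player reserves disjoint sets $U_1,\dots,U_k$ of $n_1$ fresh vertices. At stage $i$, the sets $U_i,\dots,U_k$ have size $n_i$, and he picks $x_i\in U_i$ meeting the fewest edges of the opponent. For each $j>i$ he shrinks $U_j$ to size $n_{i+1}$, and if $ij\in E(J)$ he joins $x_i$ to all vertices that he keeps.

Stage $i$ takes at most $n_i/3$ moves, so all stages take at most $n_1/2$. Thus $x_i$ starts with at most $n_1/n_i\le n_i/3$ edges of the opponent and gains at most $n_i/3$ more during the stage. So enough edges are available. The resulting graph does not depend on the choices made, and $x_1,\dots,x_k$ induce $J$.
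\end{proof}

\section{There are fast graphs that are almost rigid}\label{sec:frame}
The graph $F$ below is determined by almost all of its edges, except for the choice of one \emph{site}, which is made in the last few moves.

\begin{theorem}\label{thm:frame}
Given a graph $J$, a vertex $o$ of $J$ and $\kappa\ge4$, one can compute a graph $F_0$ with an isolated vertex $v$ and more than $\kappa$ disjoint vertex sets, called \emph{sites}, with the following properties. Each site $S$ contains an induced labeled copy $J_S$ of $J$ and a disjoint set $T_S$ of $\kappa^2$ vertices with identical neighborhoods. It comes with a set $P_S$ of $\kappa$ edges at $v$. Exactly one edge of $P_S$ meets a site, namely the \emph{key} $vo_S$. All graphs $F_S=F_0+P_S$ are isomorphic to one graph $F$, and:
\begin{enumerate}
\item $F$ is $\kappa$-connected, and vertices in sites have degree at least $4\kappa$.
\item Let $\phi$ be an isomorphism from $F_S$ to a graph with at most $\kappa-2$ edges outside $F_S$. Then $\phi$ is an automorphism of $F_0$. It permutes the sites and respects the labeled copies of $J$ and the sets $T_R$ and $P_R$ of all sites $R$.
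\item $F_0-v$ is fast. Starting from a copy of it and a fresh vertex $v$, some $P_S$ can be chosen edge by edge, with $\kappa^2$ options at each step. The options at the last step are keys of different sites.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $q=\kappa^2$ and $\ell=\kappa(\kappa+1)+1$.

\emph{Towers.} We define fast graphs $B_0,\dots,B_\ell$ and sets $X_i\subseteq V(B_i)$, starting from $B_0=K_1$ and $X_0=V(B_0)$. Give each $x\in X_i$ a \emph{label} $\lambda(x)\ge\max(4\kappa,d_{B_i}(x)+\kappa)$ which is a multiple of $2\kappa$ not used before. Put $\mu_i=\lambda-d_{B_i}$ on $X_i$ and $\mu_i=0$ elsewhere. If $i<\ell$, apply Lemma~\ref{lem:cover} to $B_i$ and $\mu_i$, and fix $q$ interchangeable complete copies. For $i=0$, also add a disjoint fast graph containing $J$ as an induced subgraph. Apply Lemma~\ref{lem:conn} to the set $X$ of all vertices outside the $q$ fixed copies. This gives $B_{i+1}$, and we put $X_{i+1}=X\cup N$.

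So $B_\ell$ is partitioned into \emph{bags}, indexed by the nodes of the complete $q$-ary tree of height $\ell$. Leaves have level $0$. A bag of level $i$ is a copy of $X_i$, so each of its vertices has a \emph{name} in $X_i$. Edges lie inside a bag or join a bag to its parent, and there adjacency depends only on names. Hence every automorphism of the rooted tree induces one of $B_\ell$. Each vertex outside the top bag has degree equal to its label and at least $\kappa$ neighbors in the parent bag. So $B_i$ is $\kappa$-connected for $i\ge1$.

Apply Lemma~\ref{lem:cover} to $B_\ell$ and $\mu_\ell$ with $\eta=1/(2r)$ and large $n$, and call the $n$ copies \emph{towers}. Label each of the $h$ hubs in turn with the least unused multiple of $2\kappa$ that is at least its degree. The degrees of the hubs and top bag vertices fall short of their labels by at most $n/2+2\kappa h^2<n$ in total. List these vertices, each as often as it falls short, and call the entries \emph{requests}.

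\emph{Connectors.} Fix a \emph{marker} in each of $X_1,\dots,X_{\ell-1}$, taking $o$ in $X_1$. In each tower, fix a path from a child of the root down to a node of level $1$, its \emph{end}. Cut this path into $\kappa+1$ segments of $\kappa$ nodes, numbered from the top. For $(j,i)\in[n]\times[\kappa+1]$ in lexicographic order, add a \emph{connector} $v_{j,i}$ adjacent to the markers in segment $i$ of tower $j$. It has at most one \emph{extra} neighbor:
\begin{itemize}
\item if $i\le\kappa$ and $j\ge2$, the $i$th vertex in the end bag of tower $j-1$;
\item if $i=\kappa+1$, the $j$th request, if there is one.
\end{itemize}
Call the result $F$. The last connector $v=v_{n,\kappa+1}$ has no extra neighbor. Delete its edges to obtain $F_0$.

Let $Q$ be the last node of segment $\kappa$ in tower $n$. Each node of level $1$ below $Q$ gives a site $S$, consisting of its bag and the set $T_S$ of vertices in the bags of its children. The set $P_S$ joins $v$ to the markers on the path from a child of $Q$ to this node. Tree automorphisms below $Q$ show that all $F_S$ are isomorphic.

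Lemma~\ref{lem:ext} applies to each connector, taking its extra neighbor first and then its markers from the top down. Indeed, the $q$ subtrees below the previous node of the path are still interchangeable. This proves (iii). Each tower together with its connectors is $\kappa$-connected, consecutive ones are joined by a matching of size $\kappa$, and hubs have large degree. This proves (i).

\emph{Rigidity.} It suffices to prove (ii) for $F_S=F$. Since $F$ has minimum degree $\kappa$, the map $\phi$ permutes $V(F)$. Call an edge \emph{broken} if its image is not an edge of $F$. At most $\kappa-2$ edges are broken, and $\phi$ changes degrees by at most $\kappa-2$. Connectors have degree $\kappa$ or $\kappa+1$, and every other degree exceeds the label by $0$, $1$ or $2$. So $\phi$ fixes the hubs, permutes the connectors and preserves names.

For $i\ge1$, the vertices in bags of level at most $i$ induce disjoint copies of $B_i$. Each copy stays connected without its broken edges, so $\phi$ permutes these copies. Hence $\phi$ permutes the towers, say by $\pi$, and acts on them by isomorphisms of the trees. In particular, no edge inside a tower is broken.

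At least two marker edges of $v_{j,i}$ are unbroken, and a connector has at most one extra neighbor. Hence $\phi(v_{j,i})=v_{\pi(j),i}$. For $j\ge2$, one of the $\kappa$ edges from the connectors of tower $j$ to the end bag of tower $j-1$ is unbroken. It follows that $\pi(j-1)=\pi(j)-1$ and that $\phi$ maps the end of tower $j-1$ to an end. So $\pi$ is the identity and $\phi$ fixes the paths in towers $1,\dots,n-1$. Finally, an unbroken edge at $v$ shows that $\phi$ fixes a node below $Q$, and hence $Q$ and its ancestors.

Every edge of $F_0$ thus lies inside a tower or has both ends fixed. This proves (ii).
\end{proof}

By (ii), every copy of $F$ has a well-defined \emph{frame} $F_0$, vertex $v$ and collection of sites. One of these, which we call \emph{its site}, has its key in the copy. Two copies are \emph{close} if each has at most $\kappa-2$ edges outside the other. Close copies differ only in the choice of the site. Vertices outside the frame under discussion are called \emph{outer}. Throughout, $m=e(F)$.

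\section{The outcome of $\R(K_{\aleph_0},\G)$ is undecidable}\label{sec:und}
\begin{theorem}\label{thm:und}
From a Turing machine $M$ one can compute a finite family $\G$ of graphs such that $P_1$ wins $\R(K_{\aleph_0},\G)$ if $M$ halts on the empty tape, and $P_2$ has a drawing strategy otherwise.
\end{theorem}
After both players have built $F$, either can threaten to win within three moves. So $P_1$ can afford only three moves that $P_2$ may ignore. We arrange that the moves he must answer allow her to simulate $M$, but not to falsify the simulation.

Given a finite set $\Sigma$, symbols $\beta,\omega\in\Sigma$ and a map $f\colon\Sigma^2\to\Sigma$, define
\[
s(i,0)=s(0,j)=\beta,\qquad s(i,j)=f\bigl(s(i-1,j),s(i,j-1)\bigr)\quad(i,j\ge1).
\]
By the usual simulation, these data can be chosen so that $\omega$ occurs in the array if and only if $M$ halts. Namely, for $i+j=2t+2$ let $s(i,j)$ record square $(i-j)/2$ of the tape at time $t$, including the state if the head is there. For odd $i+j$, let it record the two entries from which it is computed. Read $\beta$ as blank, let $f(\beta,\beta)$ be the starting square, and let $\omega$ denote a halted head. Assume $\Sigma\subseteq[p]$ with $p\ge24$.

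We apply Theorem~\ref{thm:frame} with $\kappa=10|C|$ to a complete graph on a set $C$ of \emph{constants}. It contains $o,a,b,c,c'$ and the finitely many further constants reserved below. Constants reserved for different purposes are different.

Suppose that $P_1$ owns a copy of $F$, and identify $C$ with the constants of its site. A \emph{sort} is a tuple
\[
(\eps,\chi,t,r)\in\{a,b\}\times\{X,Y\}\times\mathbb Z_3\times[p].
\]
For each $(\eps,\chi)$, reserve $24$ constants and give them the sorts $(\eps,\chi,0,r)$ with $r\le24$. They form an \emph{origin}. A \emph{mark} of an outer vertex $x$ is an edge from $x$ to a constant. For a vertex $y$ of an origin, each mark of $y$ is instead an edge from $v$ to a constant reserved for $y$ and that mark.

A \emph{fork} consists of a \emph{triple} of edges $e,h,k$ and a further edge $g$. We call $e$ its \emph{head} and $g$ its \emph{lock}. A fork is \emph{enabled} when the conditions below hold, and the violet edges witnessing them form its \emph{body}. There are three kinds.

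\medskip
\noindent\textbf{Sort forks.} Let $x$ be outer with $x\eps$ violet, let $\sigma$ be a sort with first entry $\eps$, and let $i\in[4]$. The triple consists of three marks of $x$ reserved for $(\sigma,i)$. The lock is a mark of $x$ reserved for $(\eps,i)$. The vertex $x$ \emph{has sort} $\sigma$ if $x\eps$ and all four heads for $\sigma$ are violet.

A \emph{block} of type $(\eps,\chi,t)$ consists of outer \emph{members} $x_1,\dots,x_p$ and \emph{anchors} $y_1,\dots,y_8$. Here $x_r$ has sort $(\eps,\chi,t,r)$, the vertex $y_i$ has sort $(\eps,\chi,t-1,i)$, and all edges $x_ry_i$ are violet. An origin also counts as a block, with $24$ members and no anchors. A block $P$ is a \emph{predecessor} of $B$ if its first eight members are the anchors of $B$.

\medskip
\noindent\textbf{Link forks.} Take a block of type $(\eps,\chi,t)$ with members $y_1,y_2,\dots$, an outer vertex $x$ of sort $(\eps,\chi,t+1,r)$, and $i\in[8]$. The triple is $xy_i,xy_{i+8},xy_{i+16}$. If $i+r$ is even, the lock is a mark of $x$ reserved for $(\eps,i)$. If $i+r$ is odd, it is a mark of $y_i$ reserved for $(\eps,r)$. These two kinds of locks and those of sort forks all use different constants.

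Let $B$ be an $X$-block and $B'$ a $Y$-block with the same $\eps$. If one of them is an origin, the pair $(B,B')$ \emph{shows} $\beta$. Otherwise it shows $s$ if the $s$th member of $B$ is joined in violet to the first member of $B'$.

\medskip
\noindent\textbf{Cell forks.} Suppose that $B$ and $B'$ have predecessors $P$ and $P'$, that $(P,B')$ shows $s_1$, and that $(B,P')$ shows $s_2$. Put $s=f(s_1,s_2)$. Then $e,h,k,g$ are the edges from the $s$th member of $B$ to the first four members of $B'$.

\medskip
The family $\G$ consists of the following \emph{targets}. Each is obtained from $F$ by adding edges at its site and new vertices:
\begin{enumerate}[label=(G\arabic*)]
\item a common neighbor of $a$ and $b$, and a pendant edge at $c$;
\item the body of a fork, together with $e,h,k$;
\item the body of a fork, together with $e,h,g$ and a pendant edge at $c'$;
\item two adjacent new vertices with the marks witnessing sorts $(\eps,X,t,\omega)$ and $(\eps,Y,t',1)$, and three pendant edges at $c'$.
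\end{enumerate}
Forks have finitely many shapes, so $\G$ is finite and computable from $M$.

An edge \emph{touches} a site if it joins one of its constants to $v$ or to an outer vertex. We will use three features of the targets. Every added edge that meets $F$ touches the site. Counting the key, a target has touching edges at four or more different constants, so at least $m+3$ of its edges meet $F$. Only (G1) has as few as $m+3$ edges in total.

\begin{lemma}\label{lem:conf}
Let $H$ be a graph and $W$ a set of vertices. Suppose that, after deleting at most three edges, $H[W]$ has no clique of order $|C|$ and at most $|C|$ vertices outside $W$ have a neighbor in $W$. Then every copy of $F$ in $H$ avoids $W$.
\end{lemma}
\begin{proof}
Suppose that a copy meets $W$. As it is $\kappa$-connected, it has at most $|C|+3$ vertices outside $W$. But it contains more than $\kappa$ disjoint cliques of order $|C|$, and one of them avoids these vertices and the three edges.
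\end{proof}
There are fewer sorts than constants. So the clique condition holds if vertices have unique sorts and all remaining edges inside $W$ join different sorts.

We next describe how $P_2$ \emph{answers} moves of $P_1$ once she owns a copy of $F$ and no other edge. Let $f_1,f_2,\dots$ be her moves to which none of the following rules applies.
\begin{enumerate}[label=(A\arabic*)]
\item If she claims $xa$ or $xb$ with $x$ outer, and the other edge is unclaimed, he takes it. After $f_1$, this rule stays in force only if $f_1$ meets $c$.
\item If she claims the head of an enabled fork whose lock is unclaimed, he takes the lock. After $f_1$, this rule is dropped.
\item Suppose she claims $h$ or $k$ in an enabled fork. If $e$ is unclaimed, he takes $e$. If $e$ is violet, $g$ is blue and the other of $h,k$ is unclaimed, he takes that edge.
\end{enumerate}
His other edges may be arbitrary.

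\begin{lemma}[Defense Lemma]\label{lem:def}
Suppose that $\omega$ does not occur in the array and that $P_2$ follows these rules. As long as $P_1$ has made at most three unanswered moves, every vertex has at most one sort, and she has not extended her copy of $F$ to a target.
\end{lemma}
\begin{proof}
Heads of sort forks are answered only by (A2), so no two answered ones have the same lock. If an outer vertex $x$ has a sort, then one of its four heads was answered. So $x\eps$ was claimed before $f_1$, and the other of $xa,xb$ is blue. Thus all sorts of $x$ have the same $\eps$. Two of them would give four pairs of heads with a common lock, and hence four unanswered moves. So sorts are unique.

The ends of an edge now determine which role it can play in a fork. In particular, locks are never answered, heads are answered only by (A2), and no two answered heads have the same lock.

\smallskip
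\noindent\underline{Claim}: Two blocks with a common member are equal.

We may assume that they are not origins. Orient the pair $x_ry_i$ from $x_r$ to $y_i$ if $i+r$ is even, and the other way if it is odd. Each edge then points away from the vertex carrying its lock. The resulting digraph is a directed $4$-cycle with each vertex replaced by at least four vertices. It stays strongly connected after deleting any three arcs. Delete each arc whose edge is unanswered in one of the two blocks. If the blocks agree at the start of a remaining arc, then their two edges for this arc are answered heads with the same lock, and so coincide. Hence the blocks agree everywhere, proving the claim.

\smallskip
It follows that two enabled forks whose triples meet have the same $e,h,k,g$. So the rules never conflict. Now suppose that $P_1$ owns a target extending her copy of $F$. Edges at $c$ and $c'$ are never answered.

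\underline{Target (G1)}. Rule (A1) was not in force when she claimed the first of $xa,xb$. So both edges are unanswered and come after $f_1$, and $f_1$ does not meet $c$. With the pendant edge, this gives four unanswered moves.

\underline{Target (G3)}. The lock $g$ and the pendant edge are unanswered. Since $e$ and $g$ are never blue, $e$ and $h$ are unanswered too. This again gives four.

\underline{Target (G2)}. Both $h$ and $k$ are unanswered, because an answer would be an edge of the triple. If $e$ had been answered, then (A3) would have applied to the first of $h,k$. So $\{f_1,f_2,f_3\}=\{e,h,k\}$. All edges of the body were therefore answered, by (A1) or (A2), and so before $f_1$. Hence the fork was enabled when $f_1$ was played. By (A3) we have $f_1=e$, and by (A2) the lock was already blue. But then (A3) applies to $f_2$, a contradiction.

\underline{Target (G4)}. The three pendant edges are the unanswered moves. So the edge between the two vertices with sorts is the head of a cell fork with symbol $\omega$, claimed before $f_1$. Give origins level $0$, and give a block level $i+1$ if its predecessor has level $i$. Predecessors are unique by the claim. Every edge claimed before $f_1$ that makes a pair of blocks show a symbol is the head of an enabled cell fork on that pair. By induction on time, the two blocks then have levels $i,j$ and the symbol is $s(i,j)$. So $\omega$ occurs in the array, a contradiction.
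\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:und} when $M$ does not halt]
$P_2$ builds a copy of $F$ in his first $m$ moves. Write $a',b'$ for his constants $a,b$. Let $A$ be the graph of $P_1$ before his last move, so that $e(A)=m$. All copies of $F$ with at most four edges outside $A$ are close. If there are any, then $A$ touches at most five of their sites. He chooses his last move so that neither $a'$ nor $b'$ is a constant of one of these sites, which Theorem~\ref{thm:frame}(iii) allows.

At a time specified below, he \emph{attacks} in rounds. He claims $za'$ for a fresh vertex $z$. If she claims $zb'$, which we call a \emph{response}, he starts a new round. Otherwise he claims $zb'$ and then a pendant edge, completing (G1). So apart from responses and moves that he answers, she makes at most two more moves.

Before attacking, he exchanges the names $a',b'$ if necessary, so that $b'$ is not a constant of the site touched by her latest move. If both are constants of that site, then it contains the blue edge $a'b'$ and is useless to her.

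Let $A'$ be her graph after $m+1$ moves. Say that she is \emph{close to winning} if some copy of a target has no blue edge and at most two unclaimed edges.

\smallskip
\noindent\underline{Case 1}: She is not close to winning. He attacks at once.

\smallskip
Otherwise $A'$ lies in a copy $H$ of (G1) without blue edges. Let $S$ be its site. At least two edges of $A'$ touch $S$, so $A$ touches $S$ too.

\smallskip
\noindent\underline{Case 2}: The copy of $F$ in $H$ has an unclaimed edge. He claims it, and attacks after her next move. She is then not close to winning. Indeed, a target witnessing this would contain at least $m$ edges of $A'$. Its copy of $F$ would be close to that of $H$, but would have a different site. It would therefore miss all edges of $A'$ between $S$ and outer vertices, and there are at least two of them.

\smallskip
\noindent\underline{Case 3}: She owns the copy of $F$ in $H$. He treats her one other edge as her first move after building it, and follows (A1)--(A3), disregarding responses. He starts the attack after $f_1$, and answers take priority over attacking moves. She therefore makes at most three unanswered moves other than responses.

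The vertices $z$ of the attack never have a sort, since their four heads would be unanswered. Also, $b'$ is not a constant of $S$. So $zb'$ is never an answered move or an answer, and the attack can be carried out.

\smallskip
Suppose that she completes a target $H'$. In all cases, each vertex $z$ of the attack has violet degree at most $|C|+3<\kappa$, so it is not in the copy of $F$ in $H'$. This copy has at most four edges outside $A$. In Cases 1 and 2 this is immediate. In Case 3, apply Lemma~\ref{lem:conf} to the outer vertices, in her graph without the responses. Let $S'$ be the site of $H'$.

Suppose that $H'$ contains a response $zb'$. As $z$ has no sort, $b'$ is a constant of $S'$. By the choice of $b'$, no violet edge touched $S'$ when the attack began, and no answered move touches it. But $H'$ has touching edges at three constants other than $b'$, and she had only two moves for them.

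So $H'$ contains no response. In Cases 1 and 2 this is impossible, since she was not close to winning. In Case 3, the Defense Lemma gives $S'\ne S$. Then the four edges of $H'$ touching $S'$ are all unanswered, which is impossible too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:und} when $M$ halts]
$P_1$ builds a copy of $F$ in her first $m$ moves. She must take care that the answers of $P_2$ do not help him.

Let $A$ be his graph before her last move, so that $e(A)=m-1$, and put $K=|C|+3$. Call a copy of $F$ \emph{near} if it has at most $K$ edges outside $A$. All near copies are close, and $A$ touches at most $K$ of their sites. Let $U$ contain the constants of these touched sites. For each of them that belongs to a near copy, add to $U$ the ends of the edges of that copy outside $A$. Then $|U|\le K(|C|+2K)<\kappa^2-\kappa$. So she can choose her site disjoint from $U$ and with no blue edge to her vertex $v$.

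Let $e^*$ be his next move. Her vertex $v$ has blue degree at most $\kappa$, so it lies in no site of a near copy. Let $S^*$ be the site of the near copies that $e^*$ touches, if there is one and it has no violet edge between its constants. Call one of her constants $x$ \emph{bad} if it is a constant of $S^*$ or if $e^*=vx$. Her constants form a violet clique, so at most one of them is a constant of $S^*$. If $e^*=vx$ and $S^*$ exists, then $x$ is that constant. So at most one constant is bad.

Let $C_a$ consist of $b$ and all constants reserved for $\eps=a$, and define $C_b$ symmetrically. These sets are disjoint. She picks $\eps$ such that $C_\eps$ has no bad constant.

She now builds blocks for this $\eps$, level by level from the two origins. For each member she takes a fresh vertex $x$ and claims $x\eps$, the four heads of its sort, and its eight link heads. When she has enough blocks, she claims the heads of the cell forks in order until a pair shows $\omega$. Then she completes (G4) with three pendant edges.

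In this proof, an \emph{answer} to $x\eps$ means the other of $xa,xb$, and an answer to a head means any of $h,k,g$ in its fork. She uses every triple and every lock only once. So, as long as he answers, all four edges of her next fork are unclaimed. If he fails to answer, she wins as follows.
\begin{itemize}
\item After $x\eps$, she claims the other of $xa,xb$ and then a pendant edge at $c$.
\item After a head, she claims $h$. If he does not take $k$, she claims it and has (G2). If he takes $k$, which we also count as an answer, she claims $g$ and then a pendant edge at $c'$, and has (G3).
\end{itemize}
In every case he makes at most two moves after $e^*$ that are not answers. It remains to show that he cannot complete a target $H$ in this time.

Let $W$ be the set of vertices that she introduces after $e^*$. Each answer joins two vertices of $W$ of different sorts, or joins $C_\eps$ to $W$ or to $v$. By Lemma~\ref{lem:conf}, the copy $F'$ of $F$ in $H$ avoids $W$. At most $|C|$ answers avoid $W$, so $F'$ is near. Let $S'$ be its site.

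Suppose that $A$ touches $S'$. Since her site avoids $U$, no answer is an edge of $F'$ or touches $S'$. So the at least $m+3$ edges of $H$ that meet $F'$ all come from $A$, from $e^*$ and from two further moves. These are only $m+2$ edges.

Suppose that $A$ does not touch $S'$. The constants of $S'$ form a blue clique, so at most one of them is a constant of hers. If $e^*$ touches $S'$, then none of them lies in $C_\eps$. Hence $e^*$ and the answers together supply touching edges at no more than one constant of $S'$. He needs them at three more constants and has only two moves. So $P_1$ wins.
\end{proof}

\begin{corollary}
No computable function of $\G$ bounds the number of moves that $P_1$ needs in the games $\R(K_{\aleph_0},\G)$ that she wins. If ZFC is consistent, then there is a finite family $\G$ of graphs for which the game is a draw, but ZFC does not prove this.
\end{corollary}
\begin{proof}
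Up to isomorphism there are finitely many plays of a given length, so a computable bound would make the outcome decidable. For the second statement, let $M$ search for a contradiction in ZFC.
\end{proof}

\section{$\R(K_{\aleph_0},G)$ can be a draw against any given head start}\label{sec:head}
\begin{theorem}\label{thm:head}
Let $d\ge3$ and $w\ge0$, and let $J$ be a graph. There is a $d$-connected graph $G$, containing $J$ as an induced subgraph, such that $P_2$ has a drawing strategy in $\R(K_{\aleph_0},G)$ even if $P_1$ claims $w$ extra edges before the game begins.
\end{theorem}
\begin{proof}
Put $s=d+w$ and $\kappa=10s$. Add isolated vertices $o,a,b$ to $J$ and apply Theorem~\ref{thm:frame}. We call $a_S$ and $b_S$ the \emph{roots} of the site $S$. Let $G$ consist of $F_S$ and a vertex $z$ adjacent to both roots of $S$ and to $d-2$ vertices of $T_S$. This graph is $d$-connected.

$P_2$ starts to build $F$ on fresh vertices. Write $v',a',b',T'$ for the corresponding parts of his copy. When it is complete, he attacks in rounds. He claims $z'a'$ for a fresh vertex $z'$. If she \emph{responds} with $z'b'$, he starts a new round. Otherwise he claims $z'b'$ and $d-2$ edges from $z'$ to $T'$, and wins. In this last round she makes $d-1$ moves, which we call \emph{late}.

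Let $t_0$ be his turn at which she owns exactly $m$ edges. He then needs $w+1$ more edges for $F$, all at $v'$, and $v'$ has violet degree less than $\kappa$.

\smallskip
\noindent\underline{Case 1}: At $t_0$, every copy of $F$ without blue edges has more than $s$ unclaimed edges.

He finishes $F$ and attacks. Apart from responses, she makes at most $(w+1)+(d-1)=s$ moves. Each vertex $z'$ has violet degree at most $d<\kappa$, so responses lie in no violet copy of $F$. She cannot even complete $F$.

\smallskip
\noindent\underline{Case 2}: Otherwise.

Let $F^*$ be a copy of $F$ without blue edges that has the least number $j\le s$ of unclaimed edges. She has exactly $j$ edges outside it. A \emph{spoke} of a site $S$ of $F^*$ is an edge from $S$ to an outer vertex. The spokes $ua_S$ and $ub_S$ are \emph{partners}. Call $S$
\begin{itemize}
\item \emph{dead} if $F^*_S$ has a blue edge;
\item \emph{guarded} if its key is violet and every violet spoke at a root has a blue partner;
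\item \emph{quiet} if its key is unclaimed and it has at most one violet spoke.
\end{itemize}
A site is \emph{safe} if one of these holds, and \emph{active} if its key or one of its spokes is violet.

Suppose that a move of $P_1$ makes a safe site unsafe. If it is a second spoke of a quiet site, $P_2$ restores safety by taking the key. Otherwise there is just one violet spoke at a root without a blue partner, and he takes the partner. He always \emph{answers} in this way, and we call her other moves \emph{free}. When no answer is due, he kills an unsafe site $S$ by claiming an edge of $F_S^*$. If all sites are safe, he continues to build $F$.

Every unsafe site has a violet spoke, so there are at most $j$ of them at $t_0$. Each such $F^*_S$ has at least $j$ unclaimed edges, and answered moves are not among them. Before his $i$th killing move she has made only $i-1<j$ free moves. So he kills every unsafe site before she completes its copy of $F$.

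Let $t_1$ be his first turn after completing $F$ at which no answer is due. Between $t_0$ and $t_1$ she makes at most $j+w+1\le2s$ free moves. Answered moves occur only at sites that are already active, so at most $2j+w+2\le3s$ sites become active. A vertex outside the sites meets at most one answered move and one answer for each site.

The vertex $v'$ is in no site of $F^*$, because its violet degree at $t_0$ is too small. Hence at most $2\kappa+4s+6s=3\kappa$ edges at $v'$ are claimed before he finishes. He has $\kappa^2$ options at each step, so he can finish $F$. He can also choose his last move so that neither $a'$ nor $b'$ is a root of an active site. At most one more site becomes active before $t_1$. So, after exchanging $a'$ and $b'$ if necessary, either $b'$ is not a root of an active site at $t_1$, or $a'$ and $b'$ are the two roots of one.

At $t_1$ all sites are safe, and he attacks. From now on he answers only spokes at the roots of sites that were guarded at $t_1$, by taking the partner if it is unclaimed. These exchanges do not count as moves of the round. By the choice of $b'$ they never involve $z'b'$, and they use at most $6s$ edges at $z'$. So the attack can be carried out.

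Suppose that $P_1$ completes a copy of $G$. Apart from responses, she has at most $s+2s+3s+(d-1)<7s$ edges at any outer vertex. The same bound holds for her edges on $V(F^*)$ that are not in $F^*$. So the vertices $z'$ are not in her copy of $F$. This copy therefore contains no response, and hence no outer vertex. It is thus close to $F^*$, and equals $F_S^*$ for some site $S$. Moreover, some outer vertex has $d$ violet spokes of $S$, including both spokes at the roots.

This cannot happen before $t_1$. An unsafe site is killed in time, and a safe site cannot be completed in one move. After $t_1$, the site $S$ cannot be one that was dead or guarded at $t_1$. So it was quiet. Answered moves after $t_1$ do not meet $S$. Each outer vertex has at most one spoke of $S$ that is a response or was violet at $t_1$. So the key of $S$ and $d-1$ spokes must be late moves. There are only $d-1$ late moves, a contradiction.
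\end{proof}

Since $G-z$ is fast, $P_1$ wins $\R(K_{\aleph_0},G-z)$ in the least possible number of moves. So deleting one vertex can turn a draw that survives a long head start into an immediate win.

\begin{corollary}
For every graph $J$ there is a connected graph $G$ such that $\R(K_{\aleph_0},J\sqcup G)$ is a draw.
\end{corollary}
\begin{proof}
Let $H$ be a fast graph containing $J$, and take $G$ from Theorem~\ref{thm:head} with $w=e(H)$. $P_2$ first claims a copy of $H$. It is then his turn and $P_1$ has $w+1$ edges, so he can follow the strategy above, which makes no assumption about earlier blue edges. She does not complete $G$ before he does. His copy of $G$ is disjoint from $H$, so completing it wins the game.
\end{proof}

\begin{thebibliography}{9}
\bibitem{AGXY} J.~Ai, J.~Gao, Z.~Xu and X.~Yan, \emph{Strong Ramsey game on two boards}, arXiv:2501.06830.
\bibitem{Beck02} J.~Beck, \emph{Ramsey games}, Discrete Math. 249 (2002), 3--30.
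\bibitem{Beck08} J.~Beck, \emph{Combinatorial Games: Tic-Tac-Toe Theory}, Cambridge University Press, 2008.
\bibitem{BG} N.~Bowler and F.~Gut, \emph{The $K^4$-game}, arXiv:2309.02132.
\bibitem{BO} N.~Bowler and H.~Ortm\"uller, \emph{Drawing strategies in Strong Ramsey games for 3-uniform hypergraphs}, arXiv:2512.16722.
\bibitem{DHT} S.~David, I.~Hartarsky and M.~Tiba, \emph{Strong Ramsey games in unbounded time}, European J. Combin. 86 (2020), 103096.
\bibitem{HKSS} D.~Hefetz, M.~Krivelevich, M.~Stojakovi\'c and T.~Szab\'o, \emph{Positional Games}, Birkh\"auser, 2014.
\bibitem{HKN} D.~Hefetz, C.~Kusch, L.~Narins, A.~Pokrovskiy, C.~Requil\'e and A.~Sarid, \emph{Strong Ramsey games: drawing on an infinite board}, J. Combin. Theory Ser. A 150 (2017), 248--266.
\end{thebibliography}

\end{document}
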